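# Superrigidity for maps between box spaces and sofic approximations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Das proved that a coarse embedding or equivalence of box spaces yields a uniform measure coupling of the groups. We show that this coupling is a limit of couplings given by homomorphisms, and that for higher rank lattices it can be replaced by an embedding of a finite index subgroup. In real rank at least three this remains true for maps into sofic approximations that are Lipschitz only on most edges, and a coarse equivalence with a sofic approximation forces commensurability. The main tool is a stability theorem for cocycles with values in an arbitrary countable group.

## 1. Introduction

Throughout, $\Gamma$ and $\Lambda$ are infinite finitely generated groups with left-invariant word metrics, unless stated otherwise.

### Known results

Das [Da] proved that if a box space of $\Gamma$ is coarsely equivalent to a box space of $\Lambda$, then the groups are uniformly measure equivalent (UME). From a coarse embedding he obtained a UME-embedding. The best later results that I know are these.

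- Delabie and Khukhro [DK] proved that finitely presented groups with coarsely equivalent box spaces are commensurable. This fails for lamplighter groups [KV].
- Alekseev and Finn-Sell [AF] obtained UME from a coarse equivalence of sofic approximations.
- Delabie, Koivisto and Tessera [DKT] obtained measure couplings from maps on sofic approximations that satisfy the coarse conditions only statistically.

For embeddings, and for sofic approximations, these theorems give couplings. We obtain injective homomorphisms in both situations.

### Definitions

A *box family* of $\Gamma$ is a sequence of finite Schreier graphs $X_n=\Gamma_n\backslash\Gamma$ such that each $\gamma\ne1$ has no fixed point on $X_n$ for large $n$. The $\Gamma_n$ need not be normal or nested.

A sequence of maps is *regular* if, for some $L$, all the maps are $L$-Lipschitz and have fibres of size at most $L$. It is a *coarse embedding* or *coarse equivalence* if its terms are, with uniform control. Coarse embeddings of bounded degree graphs are regular. A coarse embedding or equivalence of box spaces gives one of box families, after discarding finitely many components and reindexing [Da, KV].

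### New results

The first theorem has weaker hypotheses than Das's theorem and implies both halves of it (Remark 2.1). *Exact* groups are those with Yu's property A. They include all linear groups [GHW].

**Theorem A.** Let $f_n:\Gamma_n\backslash\Gamma\to\Lambda_n\backslash\Lambda$ be a regular map (resp. coarse embedding, coarse equivalence) of box families. Let $\pi:F\to\Gamma$ be a surjection from a finitely presented group, and put $F_n=\pi^{-1}(\Gamma_n)$. For large $n$ there are homomorphisms $\phi_n:F_n\to\Lambda_n$, with kernels $N_n$, such that:

1. The $f_n$ lift to $\phi_n$-equivariant maps $u_n:N_n\backslash F\to\Lambda$, which form a regular map (resp. coarse embedding, coarse equivalence).
2. For large $n$, a given $w\in F$ acts on $N_n\backslash F$ trivially if $\pi(w)=1$, and without fixed points otherwise.
3. If $\Lambda$ is exact, the norm of each $a\in\mathbb C[F]$ on $\ell^2(N_n\backslash F)$ tends to $\|\pi(a)\|_{C_r^*\Gamma}$. Hence $C^*_r\Gamma$ embeds in $\prod M_{k_n}(C_r^*\Lambda)/\bigoplus M_{k_n}(C_r^*\Lambda)$, where $k_n=[\Gamma:\Gamma_n]$.

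**Theorem B.** Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group with finite centre, no compact factors and real rank at least 2. Let $\Lambda$ be exact. If a box family $\Gamma_n\backslash\Gamma$ maps regularly to a box family $\Lambda_n\backslash\Lambda$, then $\Gamma_n$ is isomorphic to a subgroup of $\Lambda_n$ for all large $n$.

Conversely, if a finite index subgroup $\Gamma_0\le\Gamma$ lies in $\Lambda$, then $(\Gamma_0\cap\Lambda_n)\backslash\Gamma$ maps regularly to $\Lambda_n\backslash\Lambda$.

The conclusion is strictly stronger than a UME-embedding. For example, $\mathrm{SL}_3(\mathbb Z)$ UME-embeds in every cocompact lattice of $\mathrm{SL}_3(\mathbb R)$, but such a lattice contains no Heisenberg group. Some hypothesis on $\Gamma$ is necessary, since by Assouad's theorem box families of the Heisenberg group coarsely embed in box families of some $\mathbb Z^d$.

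A vertex of a labelled graph is *$r$-good* if its $r$-ball is isomorphic to the labelled $r$-ball of $\Lambda$. A *sofic approximation* of $\Lambda$ is a sequence of finite connected labelled graphs $Y_n$ of bounded degree in which, for each $r$, the proportion of $r$-good vertices tends to 1. Call $f_n:X_n\to Y_n$ *almost regular* if, for uniformly random $x\in X_n$:

- (a) $\lim_{L\to\infty}\limsup_n\Pr[d(f_n(x),f_n(xs))>L]=0$ for each generator $s$;
- (b) $\max_y\Pr[f_n(x)=y]\to0$;
- (c) $\Pr[f_n(x)\text{ is $r$-good}]\to1$ for each $r$.

Condition (c) is automatic when $(Y_n)$ is a box family.

**Theorem C.** Let $\Gamma$ be a lattice in a connected simple Lie group with finite centre and real rank at least 3. Let $(X_n)$ be a box family of $\Gamma$, and $(Y_n)$ a sofic approximation of $\Lambda$.

1. If there is an almost regular map $X_n\to Y_n$ and $\Lambda$ coarsely embeds in Hilbert space, then a finite index subgroup of $\Gamma$ embeds in $\Lambda$.
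2. If there is an almost regular map $X_n\to Y_n$ and $\Lambda$ is measure equivalent to $\Gamma$, then $\Gamma$ and $\Lambda$ are commensurable.
3. If $(X_n)$ and $(Y_n)$ are coarsely equivalent, then $\Gamma$ and $\Lambda$ are commensurable.

Das's main application was that box spaces of $\mathrm{SL}_m(\mathbb Z)$ do not coarsely embed in those of $\mathrm{SL}_{m'}(\mathbb Z)$ for $3\le m'<m$. For congruence quotients we determine what happens when $m'$ may be large.

**Theorem D.** Let $m\ge3$ and $a_n,b_n\to\infty$. With elementary matrices as generators, the following are equivalent.

1. For some $m'$ there is a regular map $\mathrm{SL}_m(\mathbb Z/a_n)\to\mathrm{SL}_{m'}(\mathbb Z/b_n)$.
2. For some $m'$ there are uniformly bi-Lipschitz embeddings between these graphs for all large $n$.
3. $b_n$ divides $a_n$ for all large $n$, and $\log a_n=O(\log b_n)$.

Theorem C rests on the next result. Let $\Gamma=\langle S\mid R\rangle$ be a finite presentation with $S$ symmetric, and let $X$ be a finite transitive right $\Gamma$-set. A *labelling* is a map $c:X\times S\to\Lambda$ with $c(xs,s^{-1})=c(x,s)^{-1}$. For a word $w$, let $c(x,w)$ be the product of the labels along the path from $x$ spelled by $w$. The *defect* of $c$ is $\max_{w\in R}\Pr[c(x,w)\ne1]$. Labellings of defect zero are the same as cocycles $X\times\Gamma\to\Lambda$.

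**Theorem E.** Let $\Gamma=\langle S\mid R\rangle$ be a torsion-free lattice in a connected centre-free simple Lie group $G$ of real rank at least 3. There is a function $\delta$, with $\delta(\varepsilon)\to0$ as $\varepsilon\to0$, such that for every $X$ and every countable group $\Lambda$, each labelling of defect at most $\varepsilon$ agrees with a cocycle outside a proportion $\delta(\varepsilon)$ of the edges. If $\Gamma$ is cocompact, then $\delta(\varepsilon)=O(\varepsilon)$.

This is non-abelian cocycle expansion in the sense of Dinur and Meshulam [DM]. It is known for suitable quotients of Bruhat–Tits buildings [DD] and for cocompact lattices in $F_4^{-20}$ [FL]. I know of no earlier proof for real Lie groups of higher rank. I do not know whether Theorems C and E hold in rank 2.

**Sources of ideas.** The lifting in Theorem A is a covering argument in the spirit of [DK], and part 3 is operator norm localization [CTWY]. Section 4 adapts the local correction method of [KKL, EK, DD], the cubical complexes of [DLV], and Gromov's averaging of cones. Section 5 extends cocycles along centralizers, as in Popa's cocycle superrigidity. Its use of Levi subgroups parallels [BS].

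## 2. Proofs of Theorems A and B

**Proof of Theorem A.** Fix a finite symmetric generating set $S$ of $F$, and use its image for $\Gamma$. We often omit the index $n$. The box family condition says:

$(*)$ For each $r$ and all large $n$, no nontrivial element of $\Lambda_n$ moves a point of $\Lambda$ by at most $r$.

So for large $n$ there is a unique $c(x,s)\in\Lambda$ of length at most $L$ with $f(xs)=f(x)c(x,s)$. If a word $w$ is trivial in $\Gamma$, then $c(x,w)$ fixes $f(x)$ and has length at most $L|w|$. Hence $c(x,w)=1$ for all $x$, once $n$ is large. Applying this to the relators of $F$ shows that $c$ is a cocycle for $F$.

Let $x_0$ be the base point, and write $f(x_0)=\Lambda_nh_0$. Put
$$u(w)=h_0\,c(x_0,w)\quad(w\in F),\qquad \phi(w)=h_0\,c(x_0,w)\,h_0^{-1}\quad(w\in F_n).$$
Then $\phi$ is a homomorphism into $\Lambda_n$, and $u$ is an equivariant $L$-Lipschitz lift of $f$.

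If $\pi(w)=1$, then for large $n$ we have $u(vw)=u(v)$ for all $v$, so $vwv^{-1}\in N_n$. If $\pi(w)\ne1$, then $w$ eventually has no fixed point on the quotient $X_n$ of $N_n\backslash F$. This proves part 2.

Two points of $N_n\backslash F$ with the same image in both $X_n$ and $\Lambda$ coincide. So the fibres of $u_n$ have size at most $L$.

Suppose that $(f_n)$ is a coarse embedding, so that $d(f(x),f(x'))\le r$ implies $d(x,x')\le\rho(r)$. If $d(u(v),u(v'))\le r$, then $d(v,wv')\le\rho(r)$ for some $w\in F_n$. The element $\phi(w)$ moves $u(v')$ by at most $r+L\rho(r)$. By $(*)$, $w\in N_n$ for $n\ge n(r)$. Each of the finitely many remaining $u_n$ is a coarse embedding, because it is equivariant for proper actions and its source is cocompact. So the control is uniform.

Suppose in addition that $f_n$ has $D$-dense image. Let $h\in\Lambda$ lie within $D+1$ of $u(v)$. There is $v'$ within $\rho(2D+1)$ of $v$ such that $u(v')$ lies within $D$ of the coset $\Lambda_nh$. By $(*)$, it lies within $D$ of $h$ when $n$ is large. By connectedness, $u$ has $D$-dense image. This proves part 1.

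For part 3, the lower bound on the norm follows from part 2. For the upper bound, let $a^*a$ be supported in the $r$-ball, and let $\varepsilon>0$. Property A gives nonnegative unit vectors $\xi_h\in\ell^2(\Lambda)$, supported within a fixed distance of $h$, with $\langle\xi_h,\xi_{h'}\rangle\ge1-\varepsilon$ whenever $d(h,h')\le Lr$. The functions $\chi_z(v)=\xi_{u_n(v)}(z)$ satisfy $\sum_z\chi_z^2=1$, and their supports have uniformly bounded cardinality. Expanding $a^*a$ gives, for $\zeta\in\ell^2(N_n\backslash F)$,
$$\|a\zeta\|^2\le\sum_z\|a(\chi_z\zeta)\|^2+\varepsilon\|a^*a\|_1\|\zeta\|^2 .$$
Each support splits into clusters of uniformly bounded diameter that are more than $r$ apart. By part 2, $\|a(\chi_z\zeta)\|\le\|\pi(a)\|_{C_r^*\Gamma}\|\chi_z\zeta\|$ for large $n$. This gives the upper bound.

Finally, compose $\phi_n$ with the regular representation of $\Lambda$ and induce to $F$. The result takes values in $M_{k_n}(C_r^*\Lambda)$ and is a multiple of $\ell^2(N_n\backslash F)$. This gives the embedding. ∎

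**Remark 2.1.** The group $F\times\Lambda$ acts on the locally compact space of $L$-Lipschitz maps $F\to\Lambda$. The invariant measures
$$\frac1{k_n}\sum_{v\in F_n\backslash F}\ \sum_{h\in\Lambda}\delta_{h\,u_n(v\,\cdot)}$$
give mass 1 to the compact open $\Lambda$-fundamental domain $\{u:u(1)=1\}$. In the coarse embedding (resp. equivalence) case, parts 1 and 2 show that a limit measure is supported on uniformly controlled coarse embeddings (resp. equivalences) $\Gamma\to\Lambda$. On this support $\Gamma$ acts properly (resp. properly and cocompactly). Its product with a free probability preserving $\Gamma$-action is a UME-embedding (resp. a UME). This is Das's theorem.

**Proof of Theorem B.** The lattice $\Gamma$ is finitely presented and nonamenable. Apply Theorem A with $F=\Gamma$. By part 3 and Kesten's criterion, $N_n$ has infinite index for large $n$. Margulis's normal subgroup theorem [Ma] says that a normal subgroup of infinite index in $\Gamma_n$ lies in the finite centre of the Lie group. By part 2, $N_n=1$ for large $n$. ∎

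## 3. Proof of Theorem D

Clearly (2) implies (1). Write $a=a_n$ and $b=b_n$, with $n$ large.

**(1) ⇒ (3).** Counting vertices gives $\log a=O(\log b)$. Theorem B gives an injection $\phi$ of the level $a$ principal congruence subgroup of $\mathrm{SL}_m(\mathbb Z)$ into the level $b$ one of $\mathrm{SL}_{m'}(\mathbb Z)$.

The images of $e_{12}(a)$ and $e_{23}(a)$ generate a nilpotent group, which is virtually triangularizable. So the image of $[e_{12}(ka),e_{23}(ka)]=e_{13}(k^2a^2)$ is unipotent for some $k\ge1$. By symmetry, there is $N$ such that $\phi(e_{13}(N))$ and $\phi(e_{23}(N))$ are both unipotent. The map
$$\mathbb Z^2\to M_{m'}(\mathbb Q),\qquad v\mapsto\log\phi\big(e_{13}(Nv_1)e_{23}(Nv_2)\big)$$
is additive and injective. It intertwines $g=\begin{pmatrix}1+a^2&a\\a&1\end{pmatrix}$ with $T=\operatorname{Ad}\phi(g\oplus I)$. Since $(T-1)/b$ preserves $M_{m'}(\mathbb Z)$, its determinant on an invariant rational subspace is an integer. Thus $\det((g-1)/b)=-a^2/b^2$ is an integer, and $b\mid a$.

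**(3) ⇒ (2).** Put $q=\lfloor\sqrt b\rfloor$. Fix $k$ with $q^{k-1}\ge a$ for all large $n$, and put $m'=m(k+1)$. For $x\in\mathrm{SL}_m(\mathbb Z/a)$ with integer lift $\tilde x$, let $v(x)$ be the column of $k$ blocks
$$\lfloor bq^j\tilde x/a\rfloor \bmod b,\qquad 0\le j<k,$$
rounded entrywise. It does not depend on the lift. Define
$$f(x)=\begin{pmatrix}x\bmod b&0\\v(x)&I\end{pmatrix}.$$
For a generator $s$, the matrix $v(xs)-v(x)s$ has an integer lift with uniformly bounded entries. So $f$ is uniformly Lipschitz.

Let $r=d(f(x),f(y))$. If $2^r>b^{1/4}$, then $d(x,y)=O(\log a)=O(r)$, because the source graphs are expanders.

Otherwise $f(y)=f(x)h$ for some $h\in\mathrm{SL}_{m'}(\mathbb Z)$ of word length $r$. Its entries have size at most $2^r\le b^{1/4}$. Hence $h=\begin{pmatrix}\gamma&0\\w&I\end{pmatrix}$ with $\gamma\in\mathrm{SL}_m(\mathbb Z)$, and $v(y)\equiv v(x)\gamma+w \pmod b$. Write $\|\cdot\|$ for distance to $\mathbb Z$. Each entry $\zeta$ of $(\tilde y-\tilde x\gamma)/a$ satisfies
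$$\|q^j\zeta\|\le(m+2)2^r/b<1/(2q)\qquad(0\le j<k).$$
Inductively $\|q^j\zeta\|=q^j\|\zeta\|$, so $\|\zeta\|<1/a$ and $\zeta\in\mathbb Z$. Thus $y=x\gamma$. In particular, $r=0$ forces $x=y$. Word length in $\mathrm{SL}_m(\mathbb Z)$ is at most logarithmic in the matrix norm [LMR], so $d(x,y)=O(r)$. ∎

## 4. Correcting a cochain on cubes

Let $G,\Gamma,X,\Lambda$ be as in Theorem E. Write $X=\Gamma'\backslash\Gamma$, and give $Y=\Gamma'\backslash G$ its invariant probability measure. In this section, implied constants depend only on $G$.

### 4.1. Setup

Fix a Cartan decomposition, with maximal compact subgroup $K$ and maximal split abelian subgroup $A$. Let $M=Z_K(A)$, and let $\Pi$ be the set of simple restricted roots. For $J\subset\Pi$, let $L_J\supset MA$ be the standard Levi subgroup and put $K^J=K\cap L_J$.

Choose distinct $\alpha_1,\alpha_2,\alpha_3\in\Pi$. Throughout, $\{i,j,l\}=\{1,2,3\}$. Put $a_i=\exp(tH_i)\in A$, where $\alpha_i(H_i)=1$ and all other simple roots vanish on $H_i$. The parameter $t>0$ is chosen later. The groups
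$$L_i=Z_G(a_i)=L_{\Pi\setminus\{\alpha_i\}},\qquad K_i=K\cap L_i$$
do not depend on $t$.

Let $J_i$ be the component of $\alpha_i$ in the Dynkin diagram of $\Pi\setminus\{\alpha_j,\alpha_l\}$. Since $\Pi$ is connected, $J_1\cup J_2\cup J_3=\Pi$. Let $G_i$ be the connected simple subgroup generated by the root groups of $\pm J_i$. It commutes with $a_j$ and $a_l$, and $C_i=K\cap G_i$ is maximal compact in it. We have $a_i=a_i'a_i''$, where $a_i''$ centralizes $G_i$ and $a_i'=\exp(tH_i')\in A\cap G_i$ with $H_i'\ne0$.

Let $\Omega=Y\times\{\pm1\}^3$, with its probability measure $\mu$. The compact group $\mathcal K=K\times\{\pm1\}^3$ acts freely on $\Omega$. Let $e_i$ change the $i$-th sign, and put
$$\mathcal K_i=K_i\times\langle e_j,e_l\rangle,\qquad \mathcal K_{ij}=\mathcal K_i\cap\mathcal K_j,\qquad (y,s)r_i=(ya_i^{s_i},se_i).$$
The $r_i$ are commuting measure preserving involutions, and $r_i$ commutes with $\mathcal K_i$. We view each orbit of $\langle r_1,r_2,r_3\rangle$ as the set of corners of a cube.

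**Lemma 4.1.** Call the elements of $\bigcup\mathcal K_i$ *letters*.

(a) Each element of $\mathcal K$ is a product of boundedly many letters. Each element of $\mathcal K_i$ is a product of boundedly many elements of $\mathcal K_{ij}\cup\mathcal K_{il}$.

(b) A *move* replaces a subword with letters in one $\mathcal K_i$ by another word in $\mathcal K_i$ with the same value. A word of length $\ell$ with value 1 reduces to the empty word by moves, with the number of moves and all lengths bounded in terms of $\ell$.

*Proof.* The set $K/M$ is the chamber set of the spherical building of $G$, and $K^J/M$ is a residue of type $J$. Words with letters in the sets $K^{\{\alpha\}}\setminus M$ describe galleries. Residues have finite diameter, which gives (a).

For (b), split the letters into sign changes $e_i$ and elements of the groups $K^{\{\alpha\}}$. Any two of these lie in a common $\mathcal K_i$. So the signs can be moved to the end and cancelled. Absorb letters from $M$ into their neighbours.

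A remaining nonempty word describes a closed gallery, so its type is not reduced. By Tits's solution of the word problem in Coxeter groups, boundedly many braid relations produce a type with two equal adjacent entries. Each braid relation is realized by changing the gallery inside a residue of rank 2, and this is a move. Merge the two adjacent letters and use induction. ∎

**Lemma 4.2.** There is a function $\eta$, with $\eta(\theta)\to0$ as $\theta\to0$, with the following property. Let $(\mathcal A,\mathcal B,\mathcal C)$ be $(\mathcal K_{ij},\mathcal K_{il},\mathcal K_i)$ or $(\mathcal K_i,\mathcal K_{jl},\mathcal K)$. Let $U\subset\Omega$ be $\mathcal A$-invariant. Let $W\subset\Omega$ be $\mathcal B$-invariant, with density at most $\theta$ in each $\mathcal C$-orbit. Then
$$\mu(U\cap W)\le\eta(\theta)\sqrt{\mu(U)\mu(W)}.$$

*Proof.* The groups $\mathcal A$ and $\mathcal B$ generate $\mathcal C$. Since $K^J=(K^J)^\circ M$, their identity components generate $\mathcal C^\circ$. So some product map $(\mathcal A^\circ\times\mathcal B^\circ)^N\to\mathcal C^\circ$ is onto. It is analytic, hence a submersion almost everywhere, and it sends Haar measure to an absolutely continuous measure.

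Let $P$ and $Q$ be the projections of $L^2(\mathcal C)$ onto the $\mathcal A^\circ$-invariant and $\mathcal B^\circ$-invariant functions. Then $(PQ)^N$ is convolution by an $L^1$ function, so it is compact. The positive operator $PQP$ therefore has a compact power. So $PQP$ is compact, and hence so is $PQ$.

Normalized indicators of sets of measure tending to 0 converge weakly to 0. Thus $\|PQ1_E\|_2\le\eta(\theta)\|1_E\|_2$ for sets $E\subset\mathcal C$ of measure at most $\theta$, with $\eta(\theta)\to0$. Apply this on each orbit and use Cauchy–Schwarz. ∎

**Lemma 4.3.** For each $\lambda>0$ there is $t$, depending only on $G$ and $\lambda$, such that for $\mathcal K_{jl}$-invariant sets $U,W\subset\Omega$ with $\mu(U)\le\lambda/8$,
$$\mu(U\cap Wr_i)\le\lambda(\mu(U)+\mu(W)).$$

*Proof.* By Cowling [Co], there is $m=m(G)$ such that the $m$-th tensor power of every unitary representation of $G$ without invariant vectors is tempered. Its restriction to $G_i$ is then tempered too. By [CHH], $C_i$-invariant unit vectors $v,w\in L^2_0(Y)$ satisfy
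$$|\langle a_iv,w\rangle|^m=|\langle a_i'(a_i''v),w\rangle|^m\le\Xi_{G_i}(a_i').$$
Here $\Xi_{G_i}$ is the Harish-Chandra function, which vanishes at infinity. So for large $t$, $C_i$-invariant sets $U',W'\subset Y$ satisfy
$$\mu(U'\cap W'a_i^{\pm1})\le\mu(U')\mu(W')+\lambda\sqrt{\mu(U')\mu(W')}.$$
The right side is at most $\lambda(\mu(U')+\mu(W'))$ when $\mu(U')\le\lambda/2$. Apply this to the slices of $U$ and $W$ for each of the four values of $(s_j,s_l)$. ∎

We also use the **majority rule**. Suppose that a compact group acts on a measure space, and that a $\Lambda$-valued function satisfies $\varphi(\omega k)=\varphi(\omega)$ outside a set of pairs $(\omega,k)$ of measure $\beta$. On each orbit, replace $\varphi$ by its value of frequency greater than $1/2$, or by a prescribed invariant function if there is no such value. This changes $\varphi$ on a set of measure at most $2\beta$.

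### 4.2. The correction

A *cochain* is a triple of measurable functions $c_i:\Omega\to\Lambda$ such that $c_i$ is $\mathcal K_i$-invariant and $c_i(\omega r_i)=c_i(\omega)^{-1}$. We regard $c_i(\omega)$ as the label of the edge from $\omega$ to $\omega r_i$. The set of *bad faces* of type $ij$ is
$$D_{ij}=\{\omega: c_i(\omega)c_j(\omega r_i)\ne c_j(\omega)c_i(\omega r_j)\}.$$
It is invariant under $\mathcal K_{ij}$, $r_i$ and $r_j$. Put $\Delta=\sum_{i<j}\mu(D_{ij})$.

**Proposition 4.4.** There are $t,\varepsilon_0>0$, depending only on $G$, such that every cochain with $\Delta\le\varepsilon_0$ agrees outside measure $O(\Delta)$ with a cochain having $\Delta=0$.

*Proof.* It suffices to reduce $\Delta$ by a fixed factor by changing the cochain on measure $O(\Delta)$. One then iterates and takes a limit in measure.

Let $\theta,\theta_1,\lambda\in(0,1/4]$ be parameters. Take $t$ from Lemma 4.3, and put $\varepsilon_0=\lambda\theta\theta_1/8$. Let $h$ be the average of $\sum_{i<j}1_{D_{ij}}$ over $\mathcal K$-orbits. Let $p_i$ be the average of $1_{D_{ij}}+1_{D_{il}}$ over $\mathcal K_i$-orbits. Put
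$$V=\{h>\theta\},\qquad U_i=\{p_i>\theta_1\}.$$
Then $\mu(V)\le\Delta/\theta$ and $\mu(U_i)\le\Delta/\theta_1$. So $V$, $U_i$ and $D_{ij}$ are small enough for Lemma 4.3. The set $U_i$ is invariant under $\mathcal K_i$ and $r_i$. We describe two modifications and show that one of them works.

**Step 1: some $U_i$ carries a fixed share of the defect.** A cube cannot have exactly one bad face. Apply Lemma 4.3 to the face opposite a bad face, and use the invariance of $D_{ij}$ for the four adjacent faces. This gives
$$\mu(D_{ij})\le2\lambda\mu(D_{ij})+2\mu(D_{ij}\cap D_{il})+2\mu(D_{ij}\cap D_{jl}).$$
Summing, $\Delta/2\le4\sum_i\mu(D_{ij}\cap D_{il})$. Lemma 4.2, with $W=D_{il}\setminus U_i$, gives
$$\mu(D_{ij}\cap D_{il})\le\int_{U_i}p_i+\eta(\theta_1)\Delta.$$
Fix $\theta_1$ with $\eta(\theta_1)\le1/48$. Then for some $i$,
$$\int_{U_i}p_i\ge\Delta/48.\tag{1}$$

**Step 2: changing edges.** Take this $i$ and write $U=U_i$. Put
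$$o_j(\omega)=c_j(\omega)\,c_i(\omega r_j)\,c_j(\omega r_i)^{-1},$$
and define $o_l$ likewise. The $ij$-face at $\omega$ is good exactly when $c_i(\omega)=o_j(\omega)$. The function $o_j$ is $\mathcal K_{ij}$-invariant, and $o_j(\omega r_i)=o_j(\omega)^{-1}$.

We have $o_j(\omega)=o_l(\omega)$ whenever the four faces not containing the edge from $\omega$ to $\omega r_i$ are good. Let $E=\mu\{\omega\in U:o_j(\omega)\ne o_l(\omega)\}$. Use Lemma 4.3, and then Lemma 4.2 with $W=D_{jl}\setminus V$:
$$E\le2\mu(U\cap D_{jl})+\lambda(2\mu(U)+\Delta)=O\Big(\int_Vh+\eta(\theta)\Delta+\lambda\Delta\Big).$$

On $U$, translation by an element of $\mathcal K_{ij}\cup\mathcal K_{il}$ changes $o_j$ on measure at most $2E$. By Lemma 4.1(a), translation by any element of $\mathcal K_i$ changes it on measure $O(E)$. On each $\mathcal K_i$-orbit in $U$, replace $c_i$ by the majority value of $o_j$ if there is one. The result $c'$ is a cochain, and $c_i'=o_j=o_l$ on $U$ outside measure $O(E)$.

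Faces with no $i$-edge in $U$ are unchanged. Faces with both $i$-edges in $U$ have measure $O(\lambda\mu(U))$, by Lemma 4.3. Bad faces with exactly one $i$-edge in $U$ have measure $O(E)$. By (1), the new defect satisfies
$$\Delta'\le\Delta-\Delta/48+B_1\Big(\int_Vh+\eta(\theta)\Delta+\lambda\Delta\Big),\tag{2}$$
where $B_1\ge1$ is independent of $\theta$ and $\lambda$.

**Step 3: changing all edges at a vertex.** Start again from $c$. On $V$, define $\mathcal K_{ij}$-invariant functions
$$\xi_{ij}(\omega)=c_j(\omega r_i)\,c_i(\omega r_j)^{-1}.$$
We have $\xi_{12}\xi_{23}=\xi_{13}$ at $\omega$ whenever the three faces not containing $\omega$ are good. By Lemma 4.3, this identity fails on a subset of $V$ of measure $\beta\le\lambda(3\mu(V)+\Delta)$.

We claim that there are $\mathcal K_i$-invariant functions $c_i^*:V\to\Lambda$ with
$$\xi_{ij}=(c_i^*)^{-1}c_j^*\quad\text{outside measure }O(\beta).\tag{3}$$

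Put $b_1=1$, $b_2=\xi_{12}$ and $b_3=\xi_{13}$. Then $\xi_{ij}=b_i^{-1}b_j$ outside measure $\beta$. The formula $\tau_i(\omega,k)=b_i(\omega)b_i(\omega k)^{-1}$ defines a cocycle for $\mathcal K_i$. For each $k\in\mathcal K_{ij}$, the functions $\tau_i(\cdot,k)$ and $\tau_j(\cdot,k)$ agree outside measure $2\beta$.

Using Lemma 4.1(a), choose in a Borel way a word of bounded length for each $k\in\mathcal K$. Multiply the $\tau_i$ along this word to define $\tau(\omega,k)$. Each move changes such a product on measure $O(\beta)$. So Lemma 4.1(b) gives, for all $k\in\mathcal K$ and $k'\in\mathcal K_i$,
$$\tau(\omega,kk')=\tau(\omega,k)\,\tau_i(\omega k,k')\quad\text{outside measure }O(\beta).$$
Choose a Borel transversal $V_0$ for the free action of $\mathcal K$ on $V$. For $k_0\in\mathcal K$, define $w:V\to\Lambda$ by $w(vk_0k)=\tau(vk_0,k)$, where $v\in V_0$. By Fubini, we can choose $k_0$ so that, for each $i$,
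$$(wb_i)(\omega k')=(wb_i)(\omega)$$
outside a set of pairs $(\omega,k')\in V\times\mathcal K_i$ of measure $O(\beta)$. Apply the majority rule to $wb_i$ to obtain $c_i^*$. This proves (3).

Now put $c_i'(\omega)=c_i^*(\omega)$ when $\omega\in V$ and $\omega r_i\notin V$. Give the reversed edges the inverse labels, and leave all other edges unchanged. This is a cochain.

Faces with no corner in $V$ are unchanged. Faces with at least two corners in $V$ have measure $O(\lambda\mu(V))$, by Lemma 4.3 with $W=V$ or $W=Vr_j$. A face whose only corner in $V$ is $\omega$ is good when (3) holds at $\omega$. Hence
$$\Delta'\le\Delta-\int_Vh+B_2\lambda\Delta/\theta,\tag{4}$$
where $B_2$ is independent of $\theta$ and $\lambda$.

**Step 4: choice of constants.** Put $\kappa=1/(300B_1)$. Choose $\theta$ with $\eta(\theta)\le\kappa$, and then $\lambda\le\min(\kappa,\kappa\theta/(2B_2))$. If $\int_Vh\ge\kappa\Delta$, then (4) gives $\Delta'\le(1-\kappa/2)\Delta$. Otherwise (2) gives $\Delta'\le(1-\frac1{48}+\frac1{100})\Delta$. Each modification changes the cochain on measure $O(\Delta)$. ∎

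## 5. Proof of Theorem E

Fix $t$ as in Proposition 4.4. A *lift* of $g\in G$ is a transformation $(h,y)\mapsto(h\tau(y),yg)$ of $\Lambda\times Y$, with $\tau:Y\to\Lambda$ measurable. Lifts, taken modulo null sets, form a topological group $\mathcal E=L^0(Y,\Lambda)\rtimes G$. The distance between two lifts of the same element is the measure of the set where their functions differ. This distance is invariant under left and right multiplication. Let $\iota(g)$ be the lift with $\tau=1$.

**Step 1: inducing the labelling.** Let $c$ have defect at most $\varepsilon$. Fix a shortest word for each $\gamma\in\Gamma$, and use it to define $c(x,\gamma)$. For fixed $\gamma,\gamma'$, the identity $c(x,\gamma)c(x\gamma,\gamma')=c(x,\gamma\gamma')$ fails for a proportion $O_{\gamma,\gamma'}(\varepsilon)$ of the points $x$.

Since $\Gamma$ is torsion-free, it has a right $K$-invariant Borel fundamental domain $\mathcal F\subset G$. Take $\mathcal F$ relatively compact if $\Gamma$ is cocompact. Each point of $Y$ is uniquely $xz$ with $x\in X$ and $z\in\mathcal F$. Define $\gamma(z,g)\in\Gamma$ by $zg\in\gamma(z,g)\mathcal F$. Let $\sigma_0(g)$ be the lift of $g$ with function $xz\mapsto c(x,\gamma(z,g))$. Then $\sigma_0=\iota$ on $K$, and $\sigma_0(a_i)$ commutes with $\iota(K_i)$.

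Let $Q\subset G$ be compact, and let $\mathcal F_0\subset\mathcal F$ be compact of nearly full measure. For each $g\in Q$ and most $z$, the element $\gamma(z,g)$ lies in the finite set $\Gamma\cap\mathcal F_0Q\mathcal F_0^{-1}$. It follows that
$$\sup_{g,g'\in Q}d\big(\sigma_0(g)\sigma_0(g'),\sigma_0(gg')\big)\to0\quad\text{as }\varepsilon\to0,$$
uniformly in $X$, $\Lambda$ and $c$. The bound is $O(\varepsilon)$ if $\Gamma$ is cocompact.

Call a quantity *small* if it has a bound of this kind. Call a lift of $g$ *near* if its distance to $\sigma_0(g)$ is small. We use this term only for $g$ in a sufficiently large compact set that is independent of $X$, $\Lambda$ and $c$. Inverses and bounded products of near lifts are near. We may assume that $\varepsilon$ is as close to 0 as needed.

The lifts $\sigma_0(a_i)$ define a cochain: let $c_i(y,s)$ be the value at $y$ of the function of $\sigma_0(a_i)^{s_i}$. Its defect $\Delta$ is small. By Proposition 4.4, there are near lifts $\sigma_i$ of $a_i$ that commute with each other, and such that $\sigma_i$ commutes with $\iota(K_i)$.

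**Step 2: lifting the Levi subgroups.** Let $Z_i$ be the centralizer of $\sigma_i$ in $\mathcal E$. We need two observations.

(R) *Two near lifts of the same element that both lie in $Z_i$ are equal.* Indeed, the set where their functions agree has positive measure and is $a_i$-invariant. It is conull by Moore's ergodicity theorem.

(P) *If $g\in L_i\cap L_j$ has a near lift $\tau\in Z_i$, then $\tau\in Z_j$.* This is (R) applied to $\tau\sigma_j$ and $\sigma_j\tau$.

The Lie algebra of $C_l$ is a maximal subalgebra of that of $G_l$, and $a_l$ does not normalize it. So the compact set $C_l\cup a_lC_la_l^{-1}$ generates $G_l$. Its elements have the near lifts $\iota(k)$ and $\sigma_l\iota(k)\sigma_l^{-1}$, which lie in $Z_i\cap Z_j$. By Baire's theorem, compact sets have bounded word length with respect to any compact generating set. Thus the elements of a given compact subset of $G_l$ have near lifts in $Z_i\cap Z_j$. By (P), those that belong to $L_l$ also have near lifts in $Z_l$.

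Because $J_1\cup J_2\cup J_3=\Pi$, the group $L_i$ is generated by $M$ and its intersections with $G_1$, $G_2$ and $G_3$. Also $\iota(M)\subset Z_i$. So $L_i$ has a compact generating set whose elements have near lifts in $Z_i$.

A Lie group with finitely many components is presented over any compact generating set by relations of bounded length [CH, §8.A]. By (R), these relations hold for the lifts. We obtain homomorphic lifts $\hat\sigma_i:L_i\to Z_i$. By (R), $\hat\sigma_i=\iota$ on $K_i$. By (P) and (R), $\hat\sigma_i$ and $\hat\sigma_j$ agree on a compact generating set of $L_i\cap L_j$, hence on the whole intersection.

**Step 3: lifting $G$.** The Curtis–Tits theorem [Ti, 13.32; AM] states that $G$ is the colimit of its subgroups $L_J$ with $|J|\le2$. Each of these lies in some $L_i$. So the $\hat\sigma_i$ extend to a homomorphic lift $\hat\sigma:G\to\mathcal E$. It is near on any prescribed compact set. It equals $\iota$ on $K$, since the $K_i$ generate $K$.

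The set $K\cup a_1Ka_1^{-1}$ generates $G$. So some product map $(K\times a_1Ka_1^{-1})^N\to G$ is a quotient map onto a compact set with nonempty interior. Its composite with $\hat\sigma$ is continuous. Therefore $\hat\sigma$ is continuous.

Thus $\hat\sigma$ is given by a Borel cocycle $b:Y\times G\to\Lambda$. Since $G$ is transitive on $Y$, we may assume that the cocycle identity holds everywhere [Zi, §4.2 and Appendix B].

**Step 4: returning to $X$.** Fix a compact set $B\subset\mathcal F$ of positive measure. For $z,z'\in B$ and $s\in S\cup\{1\}$, we have $\gamma(z,z^{-1}sz')=s$. By nearness and Fubini, there are $z,z'\in B$ such that
$$b(xz,z^{-1}sz')=c(x,s)\quad\text{for all }s\in S\cup\{1\}$$
outside a small proportion of $x\in X$. The formula $c'(x,\gamma)=b(xz,z^{-1}\gamma z)$ defines a cocycle on $X\times\Gamma$. Outside a small proportion of edges,
$$c'(x,s)=b(xz,z^{-1}sz')\,b(xsz,z^{-1}z')^{-1}=c(x,s).\qquad∎$$

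## 6. Proof of Theorem C

The group $\Gamma$ is residually finite, since it has a box family. So it has a finite index subgroup that meets the centre trivially. By Selberg's lemma, it has a torsion-free normal subgroup of finite index. Replace $\Gamma$ by this subgroup, and $X_n$ by one of its orbits. Conditions (a)–(c) persist, and Theorem E now applies.

**Part 1.** Fix $\varepsilon>0$. By (a), choose $L$ so that for large $n$ fewer than a proportion $\varepsilon$ of the edges are stretched by more than $L$. Let $\ell$ be the maximal length of a relator. Call an edge $(x,s)$ *short* if $f_n(x)$ and $f_n(xs)$ are $(\ell+1)L$-good and at distance at most $L$.

Label a short edge by the element of $\Lambda$ read along a shortest path from $f_n(x)$ to $f_n(xs)$. Label all other edges by 1. A relator loop made of short edges has trivial product. By (c), this labelling $c$ has defect $O(\varepsilon)$ for large $n$.

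Theorem E gives a cocycle $c'$ such that all but a proportion $\varepsilon'$ of the edges are short and satisfy $c'=c$. Call these edges *correct*. Here $\varepsilon'\to0$ as $\varepsilon\to0$, independently of $L$ and $n$.

We claim that the homomorphism $c'(x_0,\cdot):\Gamma_n\to\Lambda$ is injective for small $\varepsilon$ and large $n$. If it is not, its kernel $N$ has finite index, by the normal subgroup theorem. Consider the finite cover $\tilde X=N\backslash\Gamma$ of $X_n$, with projection $v\mapsto\bar v$. The map $u(N\gamma)=c'(x_0,\gamma)$ satisfies $u(vs)=u(v)c'(\bar v,s)$. By property (T), $\tilde X$ is an expander with constants depending only on $\Gamma$.

Apply Schoenberg's Gaussian construction to a coarse embedding of $\Lambda$. It gives a number $\rho$ and a map $\Psi$ from $\Lambda$ to the unit sphere of Hilbert space with
$$\|\Psi(h)-\Psi(h')\|^2\le\varepsilon\ \text{ if }d(h,h')\le L,\qquad \|\Psi(h)-\Psi(h')\|^2\ge1\ \text{ if }d(h,h')>\rho.$$
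The Poincaré inequality for $\Psi\circ u$ gives, for independent uniform $v,v'\in\tilde X$,
$$\Pr[d(u(v),u(v'))>\rho]=O(\varepsilon+\varepsilon').$$
So some ball $B\subset\Lambda$ of radius $\rho$ contains $u(v)$ for all but a proportion $O(\varepsilon+\varepsilon')$ of the vertices.

Keep only those edges of $\tilde X$ that lie over correct edges and have both ends in $u^{-1}(B)$. This deletes a proportion $O(\varepsilon+\varepsilon')$ of the edges. Fix $\varepsilon$ small enough in terms of $\Gamma$. By expansion, the remaining graph has a component $T\subset u^{-1}(B)$ containing more than half of the vertices.

By (c), for large $n$ there is $v_0\in T$ such that $f_n(\bar v_0)$ is $(2\rho+L+1)$-good. Let $\vartheta$ be the corresponding labelled isomorphism from the ball in $\Lambda$ to the ball around $f_n(\bar v_0)$. Induction along paths in $T$ gives
$$f_n(\bar v)=\vartheta\big(u(v_0)^{-1}u(v)\big)\qquad(v\in T).$$
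Each step stays inside the domain of $\vartheta$, because $u(T)\subset B$. Thus $f_n$ takes at most $|B|$ values on half of $X_n$. Since $|B|$ is independent of $n$, this contradicts (b).

**Part 2.** Let $G$ be the adjoint Lie group containing $\Gamma$. By Furman's theorem [Fu], there is a homomorphism $\psi:\Lambda\to\operatorname{Aut}(G)$ with finite kernel whose image is a lattice. So $\Lambda$ is quasi-isometric to a linear group, and it coarsely embeds in Hilbert space [GHW].

By part 1, a finite index subgroup $\Gamma_0\le\Gamma$ embeds in $\Lambda$. We may assume $\psi(\Gamma_0)\subset G$. This image is infinite and discrete, so by Margulis superrigidity [Ma] it is a lattice in $G$. Hence $\Gamma_0$ has finite index in $\Lambda$.

**Part 3.** A coarse equivalence is Lipschitz, has bounded fibres, and forces $|Y_n|=O(|X_n|)$. It is therefore almost regular. By [AF], the groups are measure equivalent. Apply part 2. ∎
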